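\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{mainlem}{Main Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\BB}{\mathbb B}
\newcommand{\Lie}{\mathcal L}
\newcommand{\X}{\mathcal X}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\del}{\partial}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\DMO}{\mathrm{DMO}}
\newcommand{\loc}{\mathrm{loc}}
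\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\lift}{lift}
\DeclareMathOperator{\graph}{graph}
\DeclareMathOperator{\Span}{span}

\begin{document}

\title{Local classification of generalized complex structures,\\ from continuous to analytic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Bailey proved that a smooth generalized complex structure is locally the product of a symplectic and a holomorphic Poisson structure. We prove this with no loss of regularity in every H\"older--Zygmund class of positive exponent, and in the analytic class. Dini continuity is the exact threshold for a $C^1$ normalizing chart. For merely continuous structures we obtain the normal form by a Sobolev homeomorphism. The results extend to all elliptic complex Dirac structures. The proofs use an elliptic gauge and a heat flow.
\end{abstract}

\tableofcontents

\section{Introduction}

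The generalized complex structures of Hitchin \cite{Hitchin} and Gualtieri \cite{Gualtieri} include symplectic and complex structures as extreme cases. In each of these two cases there is a local normal form, and much work has gone into finding how regular the structure must be and how regular the normalizing chart then is. We answer these questions for generalized complex structures. At low regularity the answers appear to be new for complex structures as well.

\begin{defn}
Let $M$ be a manifold of dimension $m$. Equip $\TT=(TM\oplus T^*M)\otimes\C$ with the pairing and Courant bracket
\[
\langle X+\xi,X'+\xi'\rangle=\xi(X')+\xi'(X),\qquad
[X+\xi,X'+\xi']=[X,X']+\Lie_X\xi'-\iota_{X'}d\xi .
\]
A Lagrangian subbundle $L\subset\TT$ is \emph{elliptic} if it contains no nonzero real covector. It is \emph{almost generalized complex} if $L\cap\bar L=0$, which is a stronger condition. Its \emph{type} at $x$ is $\dim_\C(L_x\cap T^*_\C)$. If $L$ is smooth, its \emph{Courant tensor} is $\langle[\cdot,\cdot],\cdot\rangle\in\Gamma(\wedge^3L^*)$. When this vanishes, $L$ is called a \emph{Dirac structure}, or a \emph{generalized complex structure} if also $L\cap\bar L=0$.
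\end{defn}

A twisting $3$-form is locally exact, so we omit it.

\begin{example}[The models]\label{models}
Let $\sigma$ be a holomorphic Poisson bivector on an open subset of $\C^k$, and let $\ell=m-2k$. Then
\[
L_\sigma=T_\C\R^\ell\oplus T_{0,1}\C^k\oplus\{\sigma(\alpha)+\alpha:\alpha\in T^*_{1,0}\C^k\}
\]
is an elliptic Dirac structure on an open subset of $\R^\ell\times\C^k$. For a $2$-form $B$ write $e^B(X+\xi)=X+\xi+\iota_XB$. If $\omega$ is a constant symplectic form on $\R^\ell$, then $e^{-i\omega}L_\sigma$ is a generalized complex structure, the product of $\omega$ and $\sigma$.
\end{example}

\begin{defn}
An \emph{equivalence} is a pair $\Phi=(B,\phi)$ consisting of a continuous closed $2$-form and a $C^1$ diffeomorphism. It acts on $\TT$ by $\phi_*\circ e^B$.
\end{defn}

We treat two cases in parallel. In the \emph{generalized complex case}, $L\cap\bar L=0$, all forms $B$ are real, and \emph{model} means $e^{-i\omega}L_\sigma$. In the \emph{elliptic case}, $B$ may be complex, and \emph{model} means $L_\sigma$.

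Abouzaid and Boyarchenko \cite{AB} split off the symplectic factor of a generalized complex structure, and Bailey \cite{Bailey} identified the remaining factor.

\begin{thm}[Abouzaid--Boyarchenko, Bailey]\label{bailey}
Near any point, a smooth generalized complex structure is smoothly equivalent to a model.
\end{thm}

Bailey's proof is a Nash--Moser iteration. He remarks that it carries over to finite differentiability, without giving an exponent; the scheme loses derivatives. Later work shows that the holomorphic Poisson germ is unique \cite{BG}, and gives normal forms for branes \cite{BaileyBranes} and near certain submanifolds \cite{BCL}, all in the smooth category. We know of no earlier result with a specified finite regularity, or in the analytic class.

To go below one derivative we must say what integrability means. There are two natural definitions. For the second, recall that $\TT$ acts on forms by $(X+\xi)\cdot\rho=\iota_X\rho+\xi\wedge\rho$, and that $L$ is the annihilator of a line bundle $K_L$ of pure spinors.

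\begin{defn}\label{integrable}
A continuous Lagrangian subbundle $L$ is \emph{integrable} if it is locally a uniform limit of smooth Lagrangian subbundles whose Courant tensors tend to $0$ in $L^p$, for some $p>1$. It is \emph{spinor-integrable} if $K_L$ locally has a continuous nowhere-zero section $\rho$ such that $d\rho=v\cdot\rho$ as distributions, for some bounded section $v$ of $\TT$.
\end{defn}

If $L$ is H\"older of exponent greater than $1/2$, its Courant tensor is a distribution, and $L$ is integrable when this distribution vanishes (Lemma \ref{young}).

\begin{defn}\label{classes}
The letter $\X$ denotes one of the following classes: $C^\infty$; the real-analytic class $C^\omega$; the H\"older--Zygmund class $\Lambda^r$ for any $0<r<\infty$; or the class $\DMO$ of functions of \emph{Dini mean oscillation}. The last is defined, after multiplying by a cutoff, by finiteness of
\[
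\|f\|_\infty+\int_0^1 o_f(t)\,\frac{dt}t,\qquad
o_f(t)=\sup_x\inf_{c}\Big(t^{-m}\int_{\BB(x,t)}|f-c|^2\Big)^{1/2}.
\]
An equivalence is \emph{of class $\X$} if $B$ and $\nabla\phi$ are of class $\X$.

For $q>m$, a \emph{$W^{1,q}$-equivalence} consists of a closed $B\in L^q$ and a homeomorphism $\phi$ with $\phi,\phi^{-1}\in W^{1,q}$. Such a $\phi$ preserves null sets and has an invertible differential almost everywhere, so $\phi_*\circ e^B$ acts almost everywhere.
\end{defn}

Every Dini continuous function is of class $\DMO$, and functions of class $\DMO$ are continuous.

\begin{mainthm}
Let $L$ be a continuous almost generalized complex structure, or a continuous elliptic Lagrangian subbundle, and let $x_0\in M$.
\begin{enumerate}
\item[(A)] If $L$ is of class $\X$, the following are equivalent near $x_0$:
\begin{enumerate}
\item[(i)] $L$ is integrable;
\item[(ii)] $L$ is spinor-integrable;
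\item[(iii)] an equivalence of class $\X$ takes $L$ to a model, with $\sigma$ vanishing at the image of $x_0$.
\end{enumerate}
In particular, if $L$ is of class $\Lambda^r$ with $r>0$, then $\phi\in\Lambda^{r+1}$ and $B\in\Lambda^r$.
\item[(B)] If $L$ is merely continuous and integrable, then for every finite $q>m$ there is a $W^{1,q}$-equivalence taking $L$, on a neighbourhood of $x_0$, to a model.
\item[(C)] Let $\varpi$ be a concave modulus of continuity with $\int_0^1\varpi(t)\,dt/t=\infty$. There is an almost complex structure near $0\in\C^2$, with modulus of continuity $O(\varpi)$, which satisfies (i) and (ii) but is not taken to a model near $0$ by any equivalence with $\phi\in C^1$.
\end{enumerate}
\end{mainthm}

The regularity in (A) cannot be improved, since $L$ is as regular as any equivalence taking it to a model. By (A) and (C), a concave modulus of continuity guarantees a $C^1$ normalizing chart exactly when it satisfies the Dini condition.

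The theorem is proved in Section \ref{final}. The analytic case is elementary (Section \ref{analytic section}), and the bulk of the paper reduces the problem to that case.

\begin{mainlem}
Let $L$ be as in the Main Theorem.
\begin{enumerate}
\item[(a)] Suppose $L$ is of class $\X\neq C^\omega$ and is integrable or spinor-integrable. Then, near $x_0$, an equivalence of class $\X$ takes $L$ to a real-analytic Dirac structure.
\item[(b)] Suppose $L$ is continuous and integrable, and $m<q<\infty$. Then, near $x_0$, a $W^{1,q}$-equivalence takes $L$ to a smooth elliptic Dirac structure, which is generalized complex in the generalized complex case.
\end{enumerate}
\end{mainlem}

\begin{rem}
In (B) the neighbourhood and the equivalence may depend on $q$, and we make no assertion about the type of the model at the image of $x_0$. We do not know whether (B) holds with spinor-integrability as the hypothesis.
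\end{rem}

\subsection{Complex and symplectic structures}

For almost complex structures of class $\Lambda^r$, the Newlander--Nirenberg theorem with charts of class $\Lambda^{r+1}$ goes back to Nijenhuis and Woolf \cite{NW} and Malgrange \cite{Malgrange} when $r>1$. Hill and Taylor \cite{HT} extended it to $r>1/2$, and more generally to $\Lambda^r\cap H^{s,p}$ with $0<r<s$, $r+s>1$ and $sp>m$. This is the lowest regularity we know of in the literature; see the account in \cite{Yao}. Street \cite{Street} treated elliptic subbundles $E\subset T_\C M$ for $r>1$. These are the case $L=E\oplus\operatorname{Ann}E$ of the Main Theorem. For integer $r$ one cannot replace $\Lambda^r$ by $C^r$ \cite{YaoCk}. For symplectic forms, the sharp H\"older version of Darboux's theorem is due to Bandyopadhyay and Dacorogna \cite{BD}.

\begin{cor}\label{NN}
Let a continuous almost complex structure be a uniform limit of smooth ones whose Nijenhuis tensors tend to $0$ in $L^p$, $p>1$. For every finite $q>m$ it has local holomorphic charts $\phi$ with $\phi,\phi^{-1}\in W^{1,q}$. If it is of class $\X$, it has holomorphic charts with $\nabla\phi$ of class $\X$.
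\end{cor}

Part (A) also shows that a smooth almost generalized complex structure which is a uniform limit of generalized complex structures has vanishing Courant tensor.

\subsection{Outline of the proof of the Main Lemma}

We write $L$ as a deformation $\eps$ of a constant structure, which has an elliptic deformation complex with differential $D$ (Section \ref{deformation section}).

\subsubsection*{The elliptic gauge}
Following Malgrange \cite{Malgrange}, we look for an equivalence after which $\eps$ solves an elliptic system. Our gauge condition is that $D^*\eps$ be $D$-exact, a variant of the Kuranishi gauge used in \cite[Section 5]{Gualtieri}. In the original coordinates it is an equation in divergence form, and the ordinary implicit function theorem solves it (Section \ref{gauge section}).

\subsubsection*{Below exponent one half}
The Maurer--Cartan equation contains products $\eps\,\nabla\eps$, which are undefined for $r\le1/2$. We use the spinor equation instead. The key point is that, in our gauge, the vector $v$ belonging to the spinor $e^\eps$ solves a linear elliptic system in which the coefficients are not differentiated. Continuity of $\eps$ is then enough to prove analyticity (Section \ref{regularity section}).

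\subsubsection*{Below the Dini condition}
By (C), the gauge cannot in general be reached by a $C^1$ map. We replace it by a heat flow which moves integrable structures by equivalences, and we bound these equivalences in $L^q$ down to time zero (Section \ref{flow section}).

\subsection*{Comments on the method}
Sections \ref{deformation section}--\ref{regularity section} give a proof of Theorem \ref{bailey} without Nash--Moser iteration, which answers the request for an easier proof in \cite{Bailey}. We use neither Theorem \ref{bailey} nor the Newlander--Nirenberg theorem. The flow is modelled on the Ricci--DeTurck flow of continuous metrics \cite{Simon,KL,Bamler}, and its existence rests on a linear estimate of Koch and Lamm. Definitions of integrability by approximation have been used for continuous real distributions \cite{LTW}.

\section{The deformation complex and spinors}\label{deformation section}

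We work near $x_0=0\in\R^m$ and regard $\TT$ as a fixed vector space. The Clifford relation is $uv+vu=\langle u,v\rangle$. An equivalence acts on spinors by $\rho\mapsto\phi_*(e^{-B}\wedge\rho)$. For $u=X+\xi$ put
\[
\Lie_u\rho=d(u\cdot\rho)+u\cdot d\rho=\Lie_X\rho+d\xi\wedge\rho ,
\]
so that $[u,v]\cdot\rho=\Lie_u(v\cdot\rho)-v\cdot\Lie_u\rho$. Throughout, $\theta$ is a smooth nonnegative radial function of integral one supported in the unit ball, and $\theta_\tau(x)=\tau^{-m}\theta(x/\tau)$.

\subsection{The constant complex}

Let $L_0$ be the fibre of $L$ at $0$. Choose a Lagrangian complement $A$ with a Hermitian metric, and a pure spinor $\rho_0$ for $L_0$. The map $a\mapsto a\cdot\rho_0$ identifies $\wedge^\bullet A$ with the space of spinors. Under it, $A$ acts by wedge product and $l\in L_0\cong A^*$ acts by the contraction $\iota_l$. From now on, degrees and wedge products in this section and in Section \ref{regularity section} refer to $\wedge^\bullet A$.

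Write $dx^j=a_j+l_j$ with $a_j\in A$ and $l_j\in L_0$. Let $\iota_j=\iota_{l_j}$, and let $a_j^*$ be the adjoint of $a_j\wedge$. Summing over repeated indices, we have
\[
d=D+\delta,\qquad D=a_j\wedge\del_j,\qquad\delta=\iota_j\del_j,\qquad D^*=-a_j^*\del_j .
\]
Since $d^2=0$, and since contractions anticommute,
\begin{equation}\label{anticommute}
D^2=0,\qquad D\delta+\delta D=0,\qquad D^*\delta+\delta D^*=0 .
\end{equation}
The operator $DD^*+D^*D$ is scalar, with symbol $|\zeta_ja_j|^2$. Ellipticity of $L_0$ says that this is positive for real $\zeta\ne0$. After a linear change of coordinates we may therefore assume
\[
DD^*+D^*D=-\Delta .
\]

For $u\in\TT$ let $u^A$ be its component in $A$. There is a real-linear map
\[
\lift:A\longrightarrow T\oplus T^*_\C,\qquad(\lift a)^A=a,
\]
where $T$ is the real tangent space. Indeed, if $E$ is the projection of $L_0$ to $T_\C$, ellipticity gives $E+\bar E=T_\C$, hence $T+E=T_\C$. In the generalized complex case $\TT=(T\oplus T^*)\oplus L_0$ over $\R$, and we take $\lift$ with values in $T\oplus T^*$.

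\subsection{The Maurer--Cartan equation}

A Lagrangian subbundle transverse to $A$ has the form $L_\eps=\{l-\iota_l\eps:l\in L_0\}$ for a unique function $\eps$ with values in $\wedge^2A$. Its spinor is $e^\eps$. For smooth $\eps$ put
\[
N(\eps)=D\eps+\iota_j\eps\wedge\del_j\eps,\qquad
\E a=\iota_j\eps\wedge\del_ja+\del_j\eps\wedge\iota_ja .
\]
The Leibniz rule gives, for any smooth $a$ with values in $\wedge^\bullet A$,
\begin{equation}\label{d formula}
d(a\wedge e^\eps)=\big(da+\E a+(\delta\eps+N(\eps))\wedge a\big)\wedge e^\eps .
\end{equation}
In particular, for a function $f$,
\begin{equation}\label{d spinor}
d(fe^\eps)=(w+fN(\eps))\wedge e^\eps,\qquad w=Df+\delta(f\eps).
\end{equation}
For sections $u,u',u''$ of $L_\eps$ we have $\langle[u,u'],u''\rangle e^\eps=-u''\cdot u'\cdot u\cdot de^\eps$. So $-N(\eps)$ is the Courant tensor, under $L_\eps\cong L_0$. The linearization of $N$ at $\eps$ is $D+\E$. Applying \eqref{d formula} to $a=\delta\eps+N(\eps)$ and using $d^2e^\eps=0$ gives, in degree four, the Bianchi identity
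\begin{equation}\label{bianchi}
(D+\E)N(\eps)=0 .
\end{equation}

If $\Phi=(B,\phi)$ has $B$ and $\nabla\phi-\Id$ small, and $\eps$ is small, then $\Phi(L_\eps)=L_{\Phi\cdot\eps}$ with
\[
(\Phi\cdot\eps)\circ\phi=\Theta(\eps,\nabla\phi-\Id,B).
\]
Here $\Theta$ is a real-analytic map of finite-dimensional spaces, defined near $0$, with $\Theta(\eps,0,0)=\eps$. For $u=X+\xi$ with $X$ real, define the infinitesimal action
\begin{equation}\label{G}
\G(u,\eps)=\frac d{d\tau}\Big|_{0}(\tau\,d\xi,\Id+\tau X)\cdot\eps=-X\cdot\nabla\eps+\Theta'(\eps)(\nabla X,d\xi).
\end{equation}
The linear map $\Theta'(\eps)$ is polynomial in $\eps$, since it describes the action of $\mathfrak{so}(\TT)$ in an affine chart of the Grassmannian. The variation of $\rho_0$ is $-\Lie_u\rho_0=-d(u^A)$, so
\begin{equation}\label{G0}
\G(u,0)=-Du^A .
\end{equation}

\subsection{Rough structures}

\begin{lem}\label{invariance}
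Equivalences preserve integrability, with the same exponent $p$, and they preserve spinor-integrability.
\end{lem}

\begin{proof}
Mollifying gives, locally, smooth equivalences $\Phi_n=(B_n,\phi_n)$ with $B_n\to B$ uniformly and $\phi_n\to\phi$ in $C^1$. If $L_n\to L$ uniformly, then $\Phi_n(L_n)\to\Phi(L)$ uniformly. The Courant tensors correspond under $\Phi_n$, so their $L^p$ norms are uniformly comparable.

The map $\rho\mapsto\phi_*(e^{-B}\wedge\rho)$ commutes with $d$ on smooth $\rho$, as one sees by passing to the limit from $\Phi_n$. By mollifying $\rho$, it also does so on continuous $\rho$ with bounded $d\rho$. It intertwines the Clifford actions, which proves the second claim.
\end{proof}

The next lemma compares Definition \ref{integrable} with distributional involutivity. It covers $\Lambda^r$ for $r>1/2$, as well as the hypotheses of \cite{HT}.

\begin{lem}\label{young}
Let $0<r,s<1$ with $r+s>1$, and let $1<p\le\infty$. Suppose that, locally, $\eps\in\Lambda^r$ and $\|\eps(\cdot+y)-\eps\|_{L^p}\le C|y|^s$. Then $N(\eps)=\lim_{\tau\to0} N(\theta_\tau*\eps)$ exists as a distribution. If it vanishes, $L_\eps$ is integrable.
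\end{lem}

\begin{proof}
This is Young's dyadic argument. Let $u,v$ be components of $\eps$, and let $u_i,v_i$ be their mollifications at scale $\tau_i=2^{-i}\tau$. For a constant $c$,
\begin{multline*}
(u_{i+1}-c)\del v_{i+1}-(u_i-c)\del v_i\\
=(u_{i+1}-u_i)\del v_{i+1}-(v_{i+1}-v_i)\del u_i+\del\big((u_i-c)(v_{i+1}-v_i)\big).
\end{multline*}
In $L^p$, the first two terms on the right are $O(\tau_i^{r+s-1})$, and $v_{i+1}-v_i$ is $O(\tau_i^s)$. The same bounds hold between any two comparable scales. Summing over $i$ therefore defines $u\,\del v$.

Now take $c=u(x)$ and test against $\theta_\tau(x-\cdot)$, on whose support $|u_i-c|\le C\tau^r$. This shows that $\theta_\tau*(u\,\del v)-u\,\del v_0$ is $O(\tau^{r+s-1})$ in $L^p$. So is $(u-u_0)\del v_0$. Hence $N(\theta_\tau*\eps)-\theta_\tau*N(\eps)\to0$ in $L^p$.
\end{proof}

\section{The analytic case}\label{analytic section}

\begin{prop}\label{analytic}
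Let $L$ be a real-analytic elliptic Dirac structure, or a real-analytic generalized complex structure, near $0$. Then an analytic equivalence takes $L$, near $0$, to a model with $\sigma$ vanishing at the image of $0$.
\end{prop}

The first step below is the holomorphic form of the splitting theorem for Dirac structures \cite{Blohmann,BLM}. The last is a Moser argument.

\begin{proof}
\emph{Splitting the complexification.} Extend $L$ to a holomorphic Dirac structure $\mathbf L$ near $0\in\C^m$. We claim that there are holomorphic coordinates $(y,z)\in\C^{m-k}\times\C^k$, a closed holomorphic $2$-form $\beta$, and a holomorphic Poisson bivector $\sigma$ on $\C^k$ with $\sigma(0)=0$, such that
\[
e^{-\beta}\mathbf L=\Span(\del/\del y)\oplus\graph\sigma .
\]
If the fibre of $\mathbf L$ at $0$ is the cotangent space, then $\mathbf L$ is the graph of a bivector vanishing at $0$, which is Poisson by involutivity.

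Otherwise choose a section $X+\xi$ with $X(0)\neq0$, and coordinates in which $X=\del_1$. Isotropy gives $\xi(\del_1)=0$. Integrating the coefficients of $\xi$ with respect to $x^1$ gives a $1$-form $\alpha$ with $\iota_Xd\alpha=\xi$. Then $e^{-d\alpha}\mathbf L$ contains $\del_1$. It is therefore orthogonal to $\del_1$ and, by involutivity, independent of $x^1$. So it is the sum of $\C\del_1$ and a Dirac structure on $\C^{m-1}$. The claim follows by induction.

\emph{The elliptic case.} Restrict $z$ and $\beta$ to $\R^m$. Then
\[
e^{-\beta}L=\{Y+z^*\alpha:Y\in T_\C\R^m,\ dz(Y)=\sigma(\alpha)\}.
\]
At $0$ the independent covectors $dz^1,\dots,dz^k$ span $L\cap T^*_\C$, which contains no nonzero real covector. Hence the $dz^j$ and $d\bar z^j$ are independent together, and $z$ extends to an analytic chart with values in $\R^\ell\times\C^k$. In this chart $e^{-\beta}L=L_\sigma$.

\emph{The generalized complex case.} Because $\sigma(0)=0$, a structure $e^{\beta'}L_\sigma$ has no nonzero real element at $0$ exactly when $\operatorname{Im}\beta'(0)$ is nondegenerate on $\R^\ell$. So $\omega=-\operatorname{Im}\beta(0)|_{\R^\ell}$ is a constant symplectic form. Write $\beta+i\omega=d\alpha$ with $\alpha$ analytic and $\alpha(0)=0$. By the same criterion,
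\[
L^s=e^{-i\omega+s\,d\alpha}L_\sigma,\qquad0\le s\le1,
\]
are generalized complex on a common neighbourhood of $0$. They join the model $L^0$ to $L^1=L$.

Decompose $\alpha=u_s+v_s$, with $u_s=X_s+\xi_s$ real and $v_s\in\Gamma(L^s)$. Let $\rho^0$ be a spinor for $L^0$, so that $\rho^s=e^{-s\,d\alpha}\wedge\rho^0$ is one for $L^s$. By integrability $d\rho^s\in\TT\cdot\rho^s$, so $\Lie_{v_s}\rho^s=v_s\cdot d\rho^s$ is a multiple $f_s\rho^s$ of $\rho^s$. Thus
\[
\del_s\rho^s=-\Lie_\alpha\rho^s=-\Lie_{X_s}\rho^s-d\xi_s\wedge\rho^s-f_s\rho^s .
\]
Since $X_s(0)=0$, its flow $\psi_s$ exists near $0$ for $s\le1$. Put $B_s=\int_0^s\psi_\tau^*d\xi_\tau\,d\tau$. Then
\[
\del_s\big(e^{B_s}\wedge\psi_s^*\rho^s\big)=-(\psi_s^*f_s)\,e^{B_s}\wedge\psi_s^*\rho^s ,
\]
so the line spanned by $e^{B_s}\wedge\psi_s^*\rho^s$ is constant. The real analytic equivalence $(B_1,\psi_1)$ therefore takes $L^0$ to $L$.
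\end{proof}

\section{Fixing the gauge}\label{gauge section}

\subsection{Function spaces}

\begin{lem}\label{spaces}
Let $\X$ be $\Lambda^r$ or $\DMO$, on the torus $\R^m/\Z^m$.
\begin{enumerate}
\item $\X$ is a Banach algebra embedded in $C^0$.
\item The operators $\del_j\del_k\Delta^{-1}$, taken to annihilate constants, are bounded on $\X$.
\item Let $\chi$ be a cutoff supported near $0$. If $f$ is of class $\X$ near $0$ and $f(0)=0$, then $\|\chi\,f(\lambda\,\cdot)\|_\X\to0$ as $\lambda\to0$.
\end{enumerate}
\end{lem}

\begin{proof}
For $\Lambda^r$, (1) and (2) are classical. For (3), the finite-difference seminorm of $f(\lambda\,\cdot)$ on a fixed ball is $O(\lambda^r)$, and its supremum tends to $0$.

For $\DMO$ we recall the argument, which is of Campanato type (compare \cite{Peetre,DK}). We have $o_{fg}\le\|f\|_\infty o_g+\|g\|_\infty o_f$. Also, the averages of $f$ over $\BB(x,s)$ and $\BB(x,t)$ differ by at most $Co_f(t)$ when $t/2\le s\le t$. So if $\int_0^1o_f\,dt/t$ is finite, the averages converge uniformly, $f$ is continuous, and $\|f\|_\infty$ is bounded by this integral and $\|f\|_{L^2}$, up to a constant. This proves (1).

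For (2), let $g=\del_j\del_k\Delta^{-1}f$, so that $\|g\|_{L^2}\le\|f\|_{L^2}$. On a ball $\BB=\BB(x,t)$, the function $g$ differs by a harmonic function from $\del_j\del_k\Delta^{-1}(1_\BB(f-c))$, computed on $\R^m$. The latter has $L^2$ norm at most $\|f-c\|_{L^2(\BB)}$. The interior gradient estimate for harmonic functions gives
\[
o_g(\kappa t)\le C\kappa\,o_g(t)+C\kappa^{-m/2}o_f(t),\qquad0<\kappa\le1/2 .
\]
Fix $\kappa$ with $C\kappa\le1/2$, integrate against $dt/t$ over $[s,1]$, absorb the first term, and let $s\to0$. This bounds $\int_0^1o_g\,dt/t$ by $C\|f\|_\DMO$.

For (3), the norm in question is at most $C\sup_{|x|\le C\lambda}|f|+C\int_0^\lambda o_f\,dt/t$.
\end{proof}

\subsection{The gauge equation}

The next proposition does not assume integrability.

\begin{prop}\label{gauge}
Let $L$ be of class $\X\ne C^\omega$ near $0$, and let $\eta>0$. An equivalence of class $\X$ fixing $0$ takes $L$, near $0$, to some $L_\eps$ with $|\eps|\le\eta$ and
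\begin{equation}\label{gauge condition}
D^*\eps+Dh=0
\end{equation}
for a continuous function $h$.
\end{prop}

\begin{proof}
First let $\X$ be $\Lambda^r$ or $\DMO$, and let $\eps^0$ be periodic and small in $\X$. We seek $\Phi=(d\xi,\Id+X)$, with $u=X+\xi$ periodic, such that $\eps=\Phi\cdot\eps^0$ satisfies \eqref{gauge condition}. The unknown is
\[
Y=(P,B,\tilde h)=(\nabla X,d\xi,h\circ\phi).
\]
Condition \eqref{gauge condition} reads $\del_j(ha_j-a_j^*\eps)=0$. Change variables by the $C^1$ map $\phi$ in its weak formulation. It becomes $\dv\F(\eps^0,Y)=0$, where
\[
\F^i(\eps^0,Y)=\det(\Id+P)\,\big((\Id+P)^{-1}\big)_{ij}\,\big(\tilde ha_j-a_j^*\Theta(\eps^0,P,B)\big).
\]
The function $\F$ is real-analytic near $0$ and vanishes there. By Lemma \ref{spaces}(1), its power series defines an analytic map near $0$ between spaces of vector-valued functions of class $\X$. Write $\F=\F'Y+R(\eps^0,Y)$, where $\F'=\del_Y\F(0,0)$. By \eqref{G0},
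\[
\dv\F'(\nabla X,d\xi,\tilde h)=D\tilde h-D^*Du^A .
\]

Given a periodic $H=(H^i)$ with values in $A^m$, set
\[
b=\Delta^{-1}\dv H,\qquad X+\xi=\lift b,\qquad\mathcal SH=(\nabla X,d\xi,-D^*b).
\]
Then $\dv\F'\mathcal SH=-(DD^*+D^*D)b=\dv H$, and $\mathcal S$ is bounded on $\X$ by Lemma \ref{spaces}(2). Since $\del_YR(0,0)=0$, the implicit function theorem solves
\[
Y+\mathcal SR(\eps^0,Y)=0
\]
for a small $Y$ depending analytically on $\eps^0$. This $Y$ lies in the image of $\mathcal S$, so it has the required form, with $B$ real in the generalized complex case. Moreover $\dv\F=-\dv R+\dv R=0$. As $P$ is small, $\phi=\Id+X$ is a diffeomorphism, and $|\eps|\le\eta$ if $\eps^0$ is small enough.

If $\eps^0$ is smooth, carry this out in $\Lambda^{1/2}$. The map $\eps^0\mapsto Y$ is analytic and commutes with translations. The translates of $\eps^0$ depend smoothly on the translation vector, so those of $Y$ do too. Hence $Y$ is smooth.

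Finally, write the given structure as $L_{\eps'}$ with $\eps'(0)=0$. By Lemma \ref{spaces}(3), the above applies to $\eps^0=\chi\,\eps'(\lambda\,\cdot)$ for small $\lambda$. Replace $\phi(x)$ by $\lambda\phi(x/\lambda)$, and replace the argument $x$ by $x/\lambda$ in $\eps$, $h$ and the coefficients of $B$. This preserves the relation defined by $\Theta$ and the homogeneous equation \eqref{gauge condition}. A translation arranges $\phi(0)=0$.
\end{proof}

\section{Regularity in the gauge}\label{regularity section}

\subsection{A linear estimate}

\begin{lem}\label{linear}
For $1<s\le q<\infty$ there is $\eta>0$ with the following property. Let $\BB'\Subset\BB$ be balls, and let $z\in L^s(\BB)$, with values in $\wedge^\bullet A$, satisfy
\[
\Delta z=\del_j\del_k(c_{jk}z+G_{jk}),
\]
where the $c_{jk}$ are measurable matrices with $|c_{jk}|\le\eta$, and $G\in L^q(\BB)$. Then
\[
\|z\|_{L^q(\BB')}\le C\big(\|G\|_{L^q(\BB)}+\|z\|_*\big),
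\]
where $\|\cdot\|_*$ is the norm dual to the $C^1$ norm on $C^\infty_c(\BB)$.
\end{lem}

\begin{proof}
Let $\Gamma$ be the fundamental solution of $\Delta$. By the mean value property, $\Gamma-\theta_\tau*\Gamma$ is supported in $|x|\le\tau$. Let $K_\tau$ be convolution with its Hessian. By the Calder\'on--Zygmund theorem, $K_\tau$ is bounded on $L^s$ and $L^q$ uniformly in $\tau$. At distance more than $\tau$ from $\del\BB$,
\[
z=\theta_\tau*z+K_\tau G+K_\tau(cz).
\]
Substitute this identity into its own last term repeatedly, with radii $\tau_i=2^{-i}\tau_0$ whose sum is less than the distance from $\BB'$ to $\del\BB$. After $n$ steps the remainder has $L^s(\BB')$ norm at most $(C\eta)^n\|z\|_{L^s}$. The $i$-th term of the resulting series has $L^q(\BB')$ norm at most
\[
(C\eta)^i\big(C'\tau_i^{-m-1}\|z\|_*+C\|G\|_{L^q}\big),
\]
where $C$ does not depend on the balls. It suffices to take $2^{m+1}C\eta<1$.
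\end{proof}

\subsection{The spinor equation}

For the rest of this section $\eps$ is continuous near $0$, satisfies \eqref{gauge condition}, and has $|\eps|\le\eta$. Here $\eta$ is small, depending only on $A$, $L_0$ and the exponent $p$ of Definition \ref{integrable}. By \eqref{anticommute},
\begin{equation}\label{coclosed}
DD^*\eps=0,\qquad D^*\delta\eps=-\delta D^*\eps=\delta Dh=-D\delta h=0 .
\end{equation}

\begin{lem}\label{spinor equation}
If $L_\eps$ is integrable or spinor-integrable, then near $0$ the distribution $w=\delta\eps$ lies in $L^s$ for some $1<s\le2$ depending only on $p$, and
\begin{equation}\label{conservation}
de^\eps=w\wedge e^\eps .
\end{equation}
\end{lem}

\begin{proof}
\emph{The integrable case.} On a ball $\BB$, let $\eps_n\to\eps$ uniformly, with $\eps_n$ smooth and $N_n=N(\eps_n)\to0$ in $L^p$. We may assume $p<2$. Fix $1<s<p$ and define $q$ by $1/s=1/p+1/q$.

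The operator $\Delta^{-1}D^*\delta$ is bounded on $L^q(\R^m)$. So for small $\eta$ a Neumann series solves
\[
g_n=\Delta^{-1}D^*\delta\big(1_\BB(g_n\eps_n+\eps_n-\eps)\big),
\]
and $g_n\to0$ in $L^q$. By \eqref{coclosed}, $f_n=1+g_n$ satisfies $\Delta f_n=D^*\delta(f_n\eps_n)$ in $\BB$. This equation is elliptic with smooth coefficients, so $f_n$ is smooth. It says that $w_n=Df_n+\delta(f_n\eps_n)$ satisfies $D^*w_n=0$. By \eqref{d spinor},
\begin{equation}\label{approximate}
d(f_ne^{\eps_n})=(w_n+f_nN_n)\wedge e^{\eps_n}.
\end{equation}
The right side is closed, which in degree two means $Dw_n+\delta(w_n\wedge\eps_n+f_nN_n)=0$. Therefore
\[
\Delta w_n=D^*\delta(w_n\wedge\eps_n+f_nN_n).
\]
Now $f_nN_n\to0$ in $L^s$, and $\|w_n\|_*\le C\|f_n\|_{L^1}$ is bounded. By Lemma \ref{linear}, $w_n$ is bounded in $L^s$ on a smaller ball. It converges to $\delta\eps$ as a distribution, hence weakly in $L^s$. Passing to the limit in \eqref{approximate} gives \eqref{conservation}.

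\emph{The spinor-integrable case.} Let $\rho=fe^\eps$ be as in Definition \ref{integrable}, with $f(0)=1$. Put $g=1/f$ and $b_j=f(a_j+\iota_j\eps)$. Then $\del_jb_j$ is the degree one part of $d\rho$, so it is bounded. Also $D^*\del_j(gb_j)=D^*\delta\eps=0$. Cutting off $b_j-a_j$ outside a small ball, we may assume that $|b_j-a_j|\le C\eta$ and that $\del_jb_j$ is bounded on all of $\R^m$. The equation for $g$ still holds near $0$.

Consider the scalar operator
\[
\mathcal Pz=D^*\del_j(zb_j)+\lambda^2z=(\lambda^2-\Delta)z+\mathcal Qz,\qquad\mathcal Qz=D^*\del_j\big(z(b_j-a_j)\big),
\]
and the Sobolev norms $\|z\|_{(i)}=\|(\lambda^2-\Delta)^{i/2}z\|_{L^2}$. We have $\|\mathcal Qz\|_{(-2)}\le C\eta\|z\|_{(0)}$. Expanding the derivative $\del_j$ also gives
\[
\|\mathcal Qz\|_{(-1)}\le C\big(\eta+\lambda^{-1}\|\del_jb_j\|_\infty\big)\|z\|_{(1)} .
\]
For large $\lambda$, then, $\mathcal P$ is an isomorphism both $L^2\to H^{-2}$ and $H^1\to H^{-1}$. If $\chi$ is a cutoff supported near $0$, then $\mathcal P(\chi g)\in H^{-1}$, because the commutator of $D^*\del_j$ with $\chi$ has order one and $gb_j$ is bounded. Hence $\chi g\in H^1$.

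It follows that $de^\eps=d(g\rho)=(dg+gv)\cdot\rho$ near $0$. This has the form $w\wedge e^\eps$ with $w$ an $A$-valued $L^2$ function. The degree one part shows that $w=\delta\eps$.
\end{proof}

\subsection{Analyticity}

\begin{prop}\label{regularity}
Under the hypotheses of Lemma \ref{spinor equation}, $\eps$ is real-analytic near $0$ and $N(\eps)=0$.
\end{prop}

\begin{proof}
We shrink the neighbourhood as needed. The right side of \eqref{conservation} is closed, so $Dw+\delta(w\wedge\eps)=0$. Since $D^*w=0$ by \eqref{coclosed},
\[
\Delta w=D^*\delta(w\wedge\eps).
\]
Lemma \ref{linear} gives $w\in L^q$ with $q=m+1$.

The degree three part of \eqref{conservation} is $D\eps+\frac12\delta(\eps\wedge\eps)=w\wedge\eps$. Since $DD^*\eps=0$,
\[
\Delta\eps=\tfrac12D^*\delta(\eps\wedge\eps)-D^*(w\wedge\eps).
\]
For a coordinate vector $e_i$, the difference quotient $z=(\eps(\cdot+\tau e_i)-\eps)/\tau$ thus satisfies
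\[
\Delta z=\tfrac12D^*\delta\big((\eps+\eps(\cdot+\tau e_i))\wedge z\big)-D^*\del_i\int_0^1(w\wedge\eps)(\cdot+t\tau e_i)\,dt .
\]
The integral is bounded in $L^q$, and $\|z\|_*\le C\|\eps\|_\infty$, uniformly in $\tau$. By Lemma \ref{linear}, $z$ is bounded in $L^q$. So $\eps\in W^{1,q}$, and in particular $\eps$ is H\"older continuous.

Formula \eqref{d spinor} is now valid almost everywhere, and comparison with \eqref{conservation} gives $N(\eps)=0$. Hence
\[
\Delta\eps=D^*(\iota_j\eps\wedge\del_j\eps).
\]
For small $\eta$ this is a strongly elliptic system in divergence form with H\"older coefficients. Schauder theory \cite[Chapter 5]{GM} gives $\eps\in C^{1,\alpha}$, and then $\eps\in C^\infty$ by induction. Smooth solutions of analytic nonlinear elliptic systems are analytic, by Morrey's theorem \cite{Morrey}.
\end{proof}

Proposition \ref{gauge}, Lemma \ref{invariance} and Proposition \ref{regularity} together prove part (a) of the Main Lemma.

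\section{Continuous structures}\label{flow section}

Let $L$ be continuous and integrable near $0$. We may assume $1<p<2$, and we fix $q>2m$. Multiply the deformation and its smooth approximations by a cutoff of small support. This gives functions $\eps^0$ and $\eps^{0,n}$ on $\R^m/\Z^m$, bounded by a small $\eta$, such that:
\begin{itemize}
\item the $\eps^{0,n}$ are smooth and converge uniformly to $\eps^0$;
\item on a ball $\BB$ about $0$, we have $L=L_{\eps^0}$ and $N(\eps^{0,n})\to0$ in $L^p$.
\end{itemize}
Constants may depend on $p$ and $q$, and $\eta$ is chosen small in terms of them. Spatial integrals are over the torus.

\subsection{The flow}

Consider the equation
\begin{equation}\label{flow}
\del_t\eps=\G(u,\eps)-D^*N(\eps),\qquad u=X+\xi=\lift(D^*\eps).
\end{equation}
By \eqref{G0} its linear part is $-DD^*\eps-D^*D\eps=\Delta\eps$. By \eqref{G} it has the form
\begin{equation}\label{flow form}
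\del_t\eps=\Delta\eps+\dv G_1+G_0,\qquad G_1=c(\eps)\nabla\eps,\quad G_0=b(\eps)(\nabla\eps,\nabla\eps),
\end{equation}
with $b$ and $c$ polynomial and $c(0)=0$.

\begin{lem}\label{existence}
For continuous periodic initial data bounded by a small $\eta$, equation \eqref{flow} has a periodic solution $\eps_t$ which is continuous for $t\ge0$, smooth for $t>0$, and satisfies
\begin{equation}\label{bounds}
|\nabla^j\eps_t|\le C_j\eta\,t^{-j/2}\qquad(j\ge0).
\end{equation}
The solution is Lipschitz in the data for the supremum norms. It is smooth up to $t=0$ if the data are smooth.
\end{lem}

\begin{proof}
This is the argument of Koch and Lamm for the Ricci--DeTurck flow. For $0<T\le\infty$ and $F$ on $\R^m\times(0,T)$, let
\[
[F]=\sup_{x,\,R^2<T}\Big(R^{-\frac m2}\|F\|_{L^2(\BB(x,R)\times(0,R^2))}+R^{\frac2{m+4}}\|F\|_{L^{m+4}(\BB(x,R)\times(R^2/2,R^2))}\Big).
\]
They prove \cite[Lemma 2.2 and Section 4]{KL} that the solution of $(\del_t-\Delta)z=\dv F_1+F_0$ satisfies
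\[
\|z\|_\infty+[\nabla z]\le C\big(\|z(0)\|_\infty+[F_1]+[\,|F_0|^{1/2}]^2\big).
\]
Thus the Duhamel integral of $\dv G_1+G_0$ is a bounded polynomial map, vanishing to second order at $0$, on the Banach space with norm $\|z\|_\infty+[\nabla z]$. The implicit function theorem gives a unique small solution, analytic in the data. By uniqueness it is periodic.

For derivatives we use Angenent's trick, as in \cite{KL}. The function $\eps_t(x+ta)$ solves the same equation with the added term $a\cdot\nabla\eps$, which is an admissible $F_0$ when $T=2$. So it depends analytically on small $a\in\R^m$. This gives \eqref{bounds} at $t=1$, and parabolic scaling gives it for all $t$.

For smooth data, translation invariance bounds all spatial derivatives up to $t=0$, and the equation then bounds the time derivatives. Continuity at $t=0$ for continuous data follows by uniform approximation.
\end{proof}

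For any smooth $W\ge0$, integrating \eqref{flow form} by parts gives
\begin{equation}\label{energy}
\int W\,\del_t|\eps|^2\le-\int W|\nabla\eps|^2+C\eta\int|\nabla W|\,|\nabla\eps| .
\end{equation}

\subsection{Decay of the Courant tensor}

The cutoff destroys integrability outside $\BB$. We show that the effect of this inside $\BB$ vanishes to infinite order at $t=0$.

\begin{lem}\label{decay}
Let $\eps_t$ be the solution with data $\eps^0$. On compact subsets of $\BB$, every spatial derivative of $N(\eps_t)$ is $O(t^j)$ for every $j$, as $t\to0$.
\end{lem}

\begin{proof}
Write $N=N(\eps_t)$, for the moment for any solution. The Courant tensor is natural under equivalences. So the term $\G$ in \eqref{flow} contributes to $\del_tN$ the term $-X\cdot\nabla N$, plus a term bilinear in $\nabla u$ and $N$ with coefficients smooth in $\eps$. By \eqref{bianchi}, the other term contributes
\[
-(D+\E)D^*N=\Delta N-D^*\E N-\E D^*N .
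\]
Altogether $\del_tN=\Delta N+\dv F_1+F_0$, where
\[
|F_1|\le C(\eta|\nabla N|+|\nabla\eps||N|),\qquad|F_0|\le C(|\nabla\eps||\nabla N|+|\nabla\eps|^2|N|).
\]

Let $\chi$ be a cutoff supported in $\BB$, and let $j\ge1$ and $\kappa>0$. Put
\[
\nu=(|N|^2+\kappa^2)^{1/2},\qquad W=\chi^{2j}(1+\mu|\eps|^2).
\]
Weights of this kind are familiar from \cite{Simon}. The constant $\mu\ge1$ is chosen below, and then $\eta$ is taken so small that $\mu\eta\le1$ and $\mu|\eps|^2\le1$. In particular $|\nabla W|\le C\chi^{2j}|\nabla\eps|+C_j\chi^{2j-1}$. We have
\[
\langle\nabla(\nu^{p-2}N),\nabla N\rangle\ge(p-1)\nu^{p-2}|\nabla N|^2,\qquad|\nabla(\nu^{p-2}N)|\le2\nu^{p-2}|\nabla N| ,
\]
for the real inner product. Integration by parts and Young's inequality therefore give
\[
\int W\del_t\nu^p\le-c\int\chi^{2j}\nu^{p-2}|\nabla N|^2+C\int\chi^{2j}\nu^p|\nabla\eps|^2+C_j\int\chi^{2j-2}\nu^p ,
\]
with $c>0$ and $C$ independent of $\mu$, $j$ and $\chi$. By \eqref{energy} with weight $\chi^{2j}\nu^p$,
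\[
\int\nu^p\del_tW\le-\mu\int\chi^{2j}\nu^p|\nabla\eps|^2+C\int|\nabla\eps|\big(\chi^{2j}\nu^{p-1}|\nabla N|+C_j\chi^{2j-1}\nu^p\big).
\]
Add the two inequalities. For $\mu$ large, independently of $j$ and $\chi$, we obtain
\[
\frac d{dt}\int W\nu^p\le C_j\int\chi^{2j-2}\nu^p .
\]

Apply this to the smooth solution with data $\eps^{0,n}$, and let $\kappa\to0$. With $E_j=\int\chi^{2j}|N|^p$ and $E_0=\int|N|^p$, it gives
\[
E_j(t)\le2E_j(0)+C_j\int_0^tE_{j-1}.
\]
By \eqref{bounds}, $E_0(t)\le Ct^{-p/2}$, which is integrable since $p<2$. For $j\ge1$ we have $E_j(0)\to0$ as $n\to\infty$. At each $t>0$ the solutions converge smoothly, by Lemma \ref{existence} and interpolation. By induction, the solution with data $\eps^0$ satisfies $E_j(t)\le C_jt^{j-p/2}$ for all $j$. Interpolating with the bounds $|\nabla^iN|\le C_it^{-(i+1)/2}$ proves the lemma.
\end{proof}

\subsection{Estimates of the generalized flow}

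Fix a time $T\le1$, and write $\mathcal D=\del_t+X\cdot\nabla$. For $0<t\le T$ define $\Phi_t=(B_t,\phi_t)$ by
\[
\mathcal D\phi_t=0,\qquad\del_tB_t+\Lie_XB_t+d\xi=0,\qquad\Phi_T=(0,\Id).
\]
Thus $\phi_t$ is the flow of $X$ from time $t$ to time $T$. The form $B_t$ is closed, and it is real in the generalized complex case. These equations say that
\begin{equation}\label{composition}
\Phi_{t+\tau}\circ(\tau\,d\xi,\Id+\tau X)=\Phi_t+O(\tau^2).
\end{equation}
Let $g_t(x)=(\nabla\phi_t\oplus(\nabla\phi_t)^{-\top})e^{B_t}$ be the orthogonal transformation of $\TT$ by which $\Phi_t$ acts at $x$. By \eqref{composition},
\[
\mathcal Dg=gk,
\]
where $k$ is linear in $\nabla^2\eps$ with constant coefficients. We have $|X|\le C\eta t^{-1/2}$, so $|\phi_t-\Id|\le C\eta\sqrt T$. By \eqref{bounds} and Gronwall's inequality, each spatial derivative of $g_t^{\pm1}$ and $\phi_t^{\pm1}$ is bounded by a power of $1/t$, uniformly in $T$.

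The pointwise bound $|k|\le C\eta/t$ is not integrable in time. The following lemma exploits the fact that $k$ is a derivative.

\begin{lem}\label{Lq}
The integral $\int|g_t|^q$ is bounded for $0<t\le T$.
\end{lem}

\begin{proof}
Put $W=|g|^q$, using the Hilbert--Schmidt norm, and $\gamma_j=g^{-1}\del_jg$. Then $|\nabla W|\le CW|\gamma|$, and
\[
\mathcal D\gamma_j=\del_jk+[\gamma_j,k]-(\del_jX^i)\gamma_i,\qquad\gamma|_{t=T}=0 .
\]
Hence
\begin{equation}\label{gamma}
|\mathcal D\gamma|\le C\eta t^{-1}|\gamma|+C|\nabla^3\eps| .
\end{equation}
Along trajectories of $X$, Gronwall's inequality gives
\[
|\gamma|\le\int_t^TC\eta s^{-3/2}(s/t)^{C\eta}ds\le C\eta t^{-1/2}.
\]
For small $\eta$ it follows that
\begin{equation}\label{slow}
|\nabla W|\le t^{-1/2}W,\qquad|\del_tW|\le t^{-1}W,\qquad|\mathcal DW|\le C\eta t^{-1}W .
\end{equation}

Fix $0<\tau<T$, and define
\[
V(t)=\int W,\qquad I_j=\int_\tau^T\!\!\int t^jW|\nabla^{j+1}\eps|^2,\qquad J=\int_\tau^T\!\!\int W|\gamma|^2 .
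\]
We prove four inequalities between these finite quantities.

\emph{First.} We have $\del_tW=-X\cdot\nabla W+H(g)\nabla^2\eps$, with $H$ smooth away from $0$ and homogeneous of degree $q$. Move one derivative off $\nabla^2\eps$, and use $|\nabla(H(g))|\le CW|\gamma|$ and $|X|\le C|\nabla\eps|$. This gives
\begin{equation}\label{Wt}
\del_tW=\dv Q_1+Q_0,\qquad|Q_1|\le CW|\nabla\eps|,\quad|Q_0|\le CW|\gamma||\nabla\eps| .
\end{equation}
Integrating,
\begin{equation}\label{one}
V(\tau)\le V(T)+C(I_0+J).
\end{equation}

\emph{Second.} Differentiate $\int W|\eps|^2$ in time, using \eqref{energy} and \eqref{Wt}, and integrate from $\tau$ to $T$. The result is
\begin{equation}\label{two}
I_0\le C\eta^2V(\tau)+C\eta(I_0+J).
\end{equation}

\emph{Third.} For $j=1,2$, let $z=\nabla^j\eps$. By \eqref{flow form} and \eqref{bounds}, $\del_tz=\Delta z+\nabla G$, where
\[
|G|\le C\eta\sum_{i=0}^jt^{(i-j)/2}|\nabla^{i+1}\eps| .
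\]
Multiply by $t^jWz$, integrate by parts, and use \eqref{slow}:
\[
\frac d{dt}\int t^jW|z|^2\le-\int t^jW|\nabla z|^2+C\sum_{i<j}\int t^iW|\nabla^{i+1}\eps|^2 .
\]
Since $\tau^j|z|^2\le C\eta^2$ at time $\tau$, this yields
\begin{equation}\label{three}
I_1+I_2\le C\eta^2V(\tau)+CI_0 .
\end{equation}

\emph{Fourth.} By \eqref{gamma}, \eqref{slow} and $|\dv X|\le C\eta/t$,
\begin{align*}
\frac d{dt}\int tW|\gamma|^2&\ge(1-C\eta)\int W|\gamma|^2-C\int tW|\gamma||\nabla^3\eps|\\
&\ge\frac12\int W|\gamma|^2-C\int t^2W|\nabla^3\eps|^2 .
\end{align*}
The integral on the left is nonnegative and vanishes at $t=T$. Hence
\begin{equation}\label{four}
J\le CI_2 .
\end{equation}

For small $\eta$, inequalities \eqref{two}--\eqref{four} give $I_0+J\le C\eta^2V(\tau)$. Then \eqref{one} gives $V(\tau)\le2V(T)$.
\end{proof}

\subsection{Proving part (b) of the Main Lemma}

\emph{The smooth structure.} Let $\tilde L_t=\Phi_t(L_{\eps_t})$. An element $\zeta\in\wedge^2A$ acts on $\TT$ by the skew map $\hat\zeta:v\mapsto-\iota_v\zeta$, and $(1+\hat\zeta)L_\eps=L_{\eps+\zeta}$. By \eqref{composition}, the term $\G$ in \eqref{flow} does not move $\tilde L_t$. The other term gives $\tilde L_t=S_t\tilde L_T$, where $S_t$ solves the pointwise linear equation
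\[
\del_tS_t=Z_tS_t,\qquad S_T=\Id,\qquad Z_t=(g_t\hat\zeta_tg_t^{-1})\circ\phi_t^{-1},\qquad\zeta_t=-D^*N(\eps_t).
\]
Let $\BB'\Subset\BB$ be a concentric ball. For small $T$, all the sets $\phi_t^{-1}(\BB')$ lie in a fixed compact subset of $\BB$. By Lemma \ref{decay} and the polynomial bounds on $g_t$ and $\phi_t$, every derivative of $Z_t$ on $\BB'$ is $O(t^j)$ for every $j$, uniformly in $T$.

Therefore $\tilde L_t$ converges in $C^\infty(\BB')$, as $t\to0$, to a smooth Lagrangian subbundle $\tilde L$. It is pointwise within $O(\eta+T)$ of $L_0$. So it is elliptic, and in the generalized complex case it is transverse to its conjugate. The Courant tensor of $\tilde L_t$ is that of $L_{\eps_t}$ transported by $\Phi_t$, and it tends to $0$ by the same bounds. Thus $\tilde L$ is a Dirac structure.

\emph{The equivalence.} The blocks of $g_t$ give $|\nabla\phi_t|+|(\nabla\phi_t)^{-1}|\le C|g_t|$ and $|B_t|\le C|g_t|^2$. Changing variables,
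\[
\int|\nabla(\phi_t^{-1})|^{q-m}=\int|(\nabla\phi_t)^{-1}|^{q-m}\det\nabla\phi_t\le C\int|g_t|^q .
\]
By Lemma \ref{Lq}, $\nabla\phi_t$, $\nabla(\phi_t^{-1})$ and $B_t$ are bounded in $L^{q/2}$, and $q/2>m$. Along a sequence $t\to0$, the maps $\phi_t$ and $\phi_t^{-1}$ converge uniformly and weakly in $W^{1,q/2}$ to mutually inverse homeomorphisms $\phi$ and $\phi^{-1}$. We may also assume that $B_t$ converges weakly to a closed form $B$. For small $T$ we have $\phi(0)\in\BB'$.

Choose spinors $\tilde\rho_t$ for $\tilde L_t$ converging uniformly to a spinor $\tilde\rho$ for $\tilde L$. Near $0$, the form $\rho_t=e^{B_t}\wedge\phi_t^*\tilde\rho_t$ is a spinor for $L_{\eps_t}$. It is a sum of uniformly convergent functions times wedge products of at most $m$ of the closed forms $d\phi_t^i$ and $B_t$.

Such products converge weakly to the products of the weak limits \cite{RRT}. Indeed, on a ball, a weakly convergent sequence of closed forms has strongly convergent primitives $\alpha_t$, and $d\alpha_t\wedge\beta_t=d(\alpha_t\wedge\beta_t)$ for closed $\beta_t$. One then inducts on the number of factors.

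Thus $\rho_t$ converges weakly to $\rho=e^B\wedge\phi^*\tilde\rho$. Since $\eps_t\to\eps^0$ uniformly, $\rho$ lies in $K_L$ almost everywhere. Since $\nabla\phi$ is invertible almost everywhere, this says that $(B,\phi)$ takes $L$ to $\tilde L$. As $q$ was arbitrarily large, part (b) is proved.\qed

\section{From the Main Lemma to the Main Theorem}\label{final}

\begin{proof}[Proof of (A) and (B)]
The models are integrable and spinor-integrable, so (iii) implies (i) and (ii) by Lemma \ref{invariance}.

Suppose (i) or (ii) holds, with $\X\ne C^\omega$. The Main Lemma gives an equivalence $(B,\phi)$ of class $\X$ taking $L$ to an analytic Dirac structure. This structure is elliptic, or generalized complex, with $L$. Proposition \ref{analytic} gives an analytic equivalence $(B',\psi)$ taking it to a model. The composite is
\begin{equation}\label{composite}
(\phi^*B'+B,\ \psi\circ\phi).
\end{equation}
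It is of class $\X$, because $\X$ is closed under products and under composition with analytic functions on the left. If $\X=C^\omega$, the smooth case shows that $L$ is a Dirac structure, and Proposition \ref{analytic} applies directly. This proves (A).

For (B), apply part (b) of the Main Lemma with exponent $2q$, and then (A) with $\X=C^\infty$. The composite \eqref{composite} is a $W^{1,q}$-equivalence.
\end{proof}

\begin{proof}[Proof of Corollary \ref{NN}]
Apply the Main Theorem to $L=T_{0,1}\oplus T^*_{1,0}$, whose Courant tensor is the Nijenhuis tensor up to a constant. Equivalences preserve type, so the model has type $m/2$ almost everywhere. This forces $\ell=0$ and $\sigma=0$. Since $e^B$ fixes covectors, $\phi^*$ takes $(1,0)$-forms to $(1,0)$-forms.
\end{proof}

\begin{proof}[Proof of (C)]
On the unit ball of $\C^2$ define
\[
\vartheta(z)=\int_{|z|}^1\varpi(t)\,\frac{dt}t,\qquad F(z)=(e^{i\vartheta(z)}z_1,\ e^{-i\vartheta(z)}z_2),\qquad F(0)=0 .
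\]
The map $F$ is a homeomorphism preserving $|z|$, and a $C^1$ diffeomorphism away from $0$. Put
\[
\alpha_1=dz_1+iz_1\,d\vartheta,\qquad\alpha_2=dz_2-iz_2\,d\vartheta .
\]
Each $z_j\,d\vartheta$ is $\varpi(|z|)$ times a form whose coefficients are smooth away from $0$ and homogeneous of degree zero. For $|y|\le|z|$, its values at $y$ and $z$ therefore differ by at most
\[
C\varpi(|z-y|)+C\varpi(|y|)\min(1,|z-y|/|y|)\le C'\varpi(|z-y|),
\]
by concavity. So $\alpha_1$ and $\alpha_2$ span the $(1,0)$-forms of an almost complex structure near $0$ with modulus $O(\varpi)$. Its spinor is $\rho=\alpha_1\wedge\alpha_2$, which equals $F^*(dz_1\wedge dz_2)$ away from $0$.

Approximate $\varpi$ uniformly by smooth functions vanishing near $0$. The corresponding maps $F_n$ are smooth diffeomorphisms, and $F_n^*(dz_1\wedge dz_2)\to\rho$ uniformly. Hence the structure is a uniform limit of smooth complex structures, and $d\rho=0$. So (i) and (ii) hold.

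Suppose an equivalence with $\phi\in C^1$ took it to a model near $0$. As in the preceding proof, $\phi$ would be a holomorphic chart. Then $\phi\circ F^{-1}$ would be continuous, injective and holomorphic away from $0$, hence biholomorphic near $0$. So $F$ would be differentiable at $0$. But $F(t,0)/t=(e^{i\vartheta(t,0)},0)$ has no limit as $t\to0^+$, since $\vartheta(t,0)$ tends continuously to infinity.
\end{proof}

\end{document}
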